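\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\Ha}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sing}{sing}

\begin{document}
\title[Regularity of optimal Robin partitions]{Regularity of optimal partitions\\ for Robin Laplacian eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the partitions of a box in $\R^d$ which minimize the sum of the first Robin eigenvalues of the cells. We prove that three cells never meet, and that where two cells meet their boundaries are of class $C^{1,1}$, with no exception if $d\le7$ and outside a set of dimension at most $d-8$ otherwise. The whole singular set has dimension less than $d-1$. For $d\le 7$ and a $C^{1,1}$ box, it is empty when the Robin parameter is small, and it misses all but $O(k^{1-1/d})$ of the $k$ cells for any fixed value of the parameter.
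\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the regularity of the free boundaries in a multiphase shape optimization problem with Robin boundary conditions. Let $D\subset\R^d$, $d\ge2$, be a bounded open set with Lipschitz boundary, let $\beta>0$, and consider the problem
$$(P)\qquad \inf\ \sum_{i=1}^k\lambda_1(\Om_i,\beta).$$
The cells $\Om_i$ are pairwise disjoint open subsets of $D$, with countably rectifiable boundaries of finite $\Ha^{d-1}$ measure, and
$$\lambda_1(\Om,\beta):=\inf_{u\in (H^1(\Om)\cap L^\infty(\Om))\setminus\{0\}}\frac{\int_\Om|\nabla u|^2\,dx+\beta\int_{\partial\Om}[(u^+)^2+(u^-)^2]\,d\Ha^{d-1}}{\int_\Om u^2\,dx},$$
where $u^\pm$ are the two traces of $u$, extended by zero outside $\Om$.

Bucur, Fragal\`a and Giacomini \cite{BFG} proved that $(P)$ has a solution. They first solve the free discontinuity problem
$$(\overline P)\qquad \inf\ \sum_{i=1}^k\frac{\J(u_i)}{\int u_i^2\,dx},\qquad \J(u):=\int_{\R^d}|\nabla u|^2\,dx+\beta\int_{J_u}[(u^+)^2+(u^-)^2]\,d\Ha^{d-1},$$
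among nontrivial functions $u_i\ge0$ vanishing outside $D$, with $u_i^2\in SBV(\R^d)$ and $u_iu_j=0$ for $i\ne j$. They then take for $\Om_i$ the union of the components of $\R^d\setminus\overline{J_{u_i}}$ on which $u_i$ is not zero. By an \emph{optimal partition} we always mean a $k$-tuple obtained in this way from a solution of $(\overline P)$. Some normalization is needed, since a point can be removed from a cell at no cost. The jump sets are shown in \cite{BFG} to be essentially closed and Ahlfors regular (see also \cite{BFG2}), and the regularity of the free boundaries is left there as an open question.

For Dirichlet eigenvalues the corresponding question is well understood: the interfaces are smooth outside a rectifiable set of codimension two, which contains the triple junctions \cite{CL,Al,OV}. The Robin problem is of a different nature. At small scales it behaves like the Mumford--Shah problem, in which bulk and surface energies compete on equal terms. The planar Mumford--Shah conjecture has recently been settled \cite{De,OA}, but in higher dimensions blow-up limits are not even known to be cones. For the one-phase Robin problem of thermal insulation, Caffarelli and Kriventsov \cite{CK} gave geometric criteria for flatness, Kriventsov \cite{K} proved that a flat free boundary is the union of two $C^{1,\alpha}$ graphs, and Labourie and Milakis \cite{LM} deduced that the singular set has dimension less than $d-1$. To our knowledge, these are the best results available for $d\ge3$, and no smoothness result is known for $(P)$ in these dimensions.

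We show that the points where different phases meet, which are the singular ones in most partition problems, are here as regular as an area-minimizing hypersurface. Call a point $x\in\bigcup_i\partial\Om_i$ \emph{regular} if, near $x$ and in suitable orthonormal coordinates, the set $\bigcup_i\Om_i$ coincides with
$$\{x_d>f_1(x')\}\qquad\text{or}\qquad\{x_d>f_1(x')\}\cup\{x_d<f_2(x')\},$$
where $f_1\ge f_2$ are of class $C^{1,1}$. The remaining points of $\bigcup_i\partial\Om_i$ form the closed \emph{singular set} $\Sigma$. The \emph{contact set} $\Gamma$ consists of the points $x$ which, for some ball $B\ni x$, lie in the closure of two different components of $B\cap\bigcup_i\Om_i$. It contains all the interfaces $\partial\Om_i\cap\partial\Om_j$, as well as the inner cracks which locally disconnect a cell. The set $D\setminus\bigcup_i\Om_i$ is called the \emph{empty chamber}.

\begin{theorem}\label{t:main}
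For all $d\ge2$, $k\ge1$ and $\beta>0$, every optimal partition has the following properties.
\begin{itemize}
\item[(i)] The set $\Sigma\cap\Gamma\cap D$ is empty if $d\le7$, and has Hausdorff dimension at most $d-8$ if $d\ge8$.
\item[(ii)] No point of $D$ lies in the closure of three cells.
\item[(iii)] If $\partial D$ is of class $C^{1,1}$, then $\Sigma\cap\partial D=\emptyset$, and no point of $\partial D$ lies in the closure of two cells.
\item[(iv)] The set $\Sigma\cap D$ has Hausdorff dimension at most $d-1-c$, with $c=c(d)>0$. If $d\le7$, the empty chamber has positive lower density at each of its points; in particular there are no crack tips.
\end{itemize}
\end{theorem}

Thus, for $d\le7$, a singularity can only occur where a single cell faces the empty chamber. Our second result excludes this too when the cells are small compared with $1/\beta$. This is the regime of the honeycomb asymptotics of \cite{BF1,BF2}.

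\begin{theorem}\label{t:small}
Let $d\le7$ and let $\partial D$ be of class $C^{1,1}$. For every optimal partition:
\begin{itemize}
\item[(i)] at most $C\beta(\beta+k^{1/d})^{d-1}$ cells have a singular point on their boundary, where $C=C(D)$;
\item[(ii)] for every $L\ge1$ there is $\delta=\delta(D,L)>0$ such that, if $\beta\le\delta k^{1/d}$ and $|\Om_i|\le L/k$, then every connected component of $\Om_i$ is a domain of class $C^{1,1}$.
\end{itemize}
\end{theorem}

For fixed $k$ and small $\beta$, statement (ii) applies to all the cells, so that $(P)$ has a classical solution. For fixed $\beta$ and $k\to\infty$, it applies to all but $o(k)$ cells.

Theorem \ref{t:main} is proved in Section \ref{sec:proof} and Theorem \ref{t:small} in Section \ref{sec:small}, after some background material in Section \ref{sec:prel}. We do not use the results of \cite{CK,K,LM}. The main steps are the following.

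\begin{itemize}
\item[I.] \emph{A one-sided inequality.} Removing parts of a cell gives an inequality for $\log u_i$ which controls at once the Dirichlet energy and, from above, the mean curvature of the cell. The computation is close to the Bossel--Daners method \cite{Da}. It allows us to treat the other cells as obstacles with bounded curvature, as Caroccia \cite{Ca} did for Cheeger clusters following Barozzi and Massari \cite{BM}.
\item[II.] \emph{Flat pieces.} A local component of a cell which is flat, and on which $\log u_i$ oscillates little, is an almost minimizer of the perimeter, hence a $C^{1,\alpha}$ domain.
\item[III.] \emph{Splitting.} If the gradient is small in $L^1$, then $\log u_i$ oscillates little on every local component.
\item[IV.] \emph{Blow-up at contact points.} This is the core of the proof. Between two touching phases of a blow-up limit we insert an area-minimizing hypersurface. By Simon's maximum principle \cite{Si} each phase adheres to it somewhere. Step I then forces the limit gradient to vanish there, and by unique continuation it vanishes on the whole component. Related maximum principles are found in \cite{ZZ}, and the fact that flatness forces the energy to be small appears in \cite{K}.
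\item[V.] \emph{Optimal regularity and conclusion.} Two touching sheets solve a two-membrane problem, which gives $C^{1,1}$ regularity. The dimension bounds follow from covering arguments.
\end{itemize}

Two questions remain open. We do not know whether $\Sigma$ is empty for all values of $\beta$ when $3\le d\le7$; away from $\Gamma$, our general bound is only the counterpart of the one in \cite{LM}. Nor do we know whether the bound $d-8$, which is sharp for area-minimizing hypersurfaces, is attained by an optimal partition.

\section{Preliminaries}\label{sec:prel}

\subsection{Basic notation}
We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $P(E;A)=|D\1_E|(A)$. We denote by $\spt E$ the support of the measure $\1_E\,dx$, and by $\Ha^s_\infty$ the Hausdorff content. Unless otherwise stated, the positive constants $c,C,N$ depend only on $d$. We refer to \cite{AFP} for $BV$ and $SBV$ functions. We use two elementary facts.
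\begin{itemize}
\item[(E1)] If $m$ is nondecreasing on $[\frac12,1]$, $m(\frac12)>0$ and $(t-s)^2m(s)^{\frac{d-1}d}\le C\,m(t)$ for $\frac12\le s<t\le1$, then $m(1)\ge c$. This is De Giorgi's iteration lemma.
\item[(E2)] If $A\subset\R^d$ and $s>0$, then $\limsup_{\rho\to0}\rho^{-s}\Ha^s_\infty(A\cap B_\rho(x))\ge c(s)>0$ for $\Ha^s$-a.e.\ $x\in A$; see \cite[Chapter 11]{Gi}.
\end{itemize}

\subsection{Perimeter minimizers}
A set is \emph{standard} in $B_r(x)$ if, in some orthonormal coordinates, its intersection with $B_r(x)$ equals $B_r(x)\cap\{x_d>f(x')\}$, where $f\in C^1(\R^{d-1})$, $|\nabla f|\le1$ and $[\nabla f]_{C^{0,1/8}}\le r^{-1/8}$. This intersection may be empty or the whole ball. The property passes to smaller balls. We measure flatness by
$$b(E,x,r):=\inf_H\ r^{-d}|(E\Delta H)\cap B_r(x)|,$$
where $H$ ranges over all half-spaces, whose boundary need not meet the ball.

A \emph{minimizer} in a ball is a set which minimizes the perimeter under compactly supported perturbations. We choose the open representative whose boundary is the support of $|D\1_E|$. We need the following results.
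\begin{itemize}
\item[(M1)] (See \cite{Gi}.) The boundary of a minimizer $E$ is a stationary hypersurface with $\Ha^{d-1}(\partial E\cap B_\rho(y))\le C\rho^{d-1}$, and its components are locally finite. It is smooth outside a closed set $\sing E$, which is empty if $d\le7$ and has dimension at most $d-8$ otherwise.
\item[(M2)] (De Giorgi, Tamanini \cite{Ta}.) There is $\e_*(d)>0$ with the following property. If $b(E,0,1)\le\e_*$ and
$P(E;B_\rho(z))\le P(G;B_\rho(z))+\e_*\rho^{d-\frac12}$
whenever $E\Delta G\Subset B_\rho(z)\subset B_1$, then $E$ is equivalent to a standard set in $B_{1/2}$.
\item[(M3)] (Simon \cite{Si}.) If $E\subset E'$ are minimizers in a ball and $y\in\partial E\cap\partial E'$ is a point of the ball, then the connected components of $\partial E$ and $\partial E'$ through $y$ coincide.
\end{itemize}

\subsection{Barriers}
Let $B$ be a ball or $\R^d$, and let $\kappa\in L^1_{\rm loc}(B)$. A set $O$ of locally finite perimeter is a \emph{$\kappa$-barrier} in $B$ if
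\begin{equation}\label{f:bar}
\int\varphi\,d|D\1_O|+\int_O\kappa\varphi\le\int_O|\nabla\varphi|\qquad\text{for all }0\le\varphi\in C_c^\infty(B).
\end{equation}
A finite disjoint union of $\kappa$-barriers is a $\kappa$-barrier. A sequence of $(-\Lambda_n)$-barriers with $\Lambda_n\to0$ subconverges in $L^1_{\rm loc}$ to a $0$-barrier. If $\partial D$ is of class $C^{1,1}$, the exterior of $D$ is a $(-\Lambda_D)$-barrier for some constant $\Lambda_D$: apply the divergence theorem to a Lipschitz extension of the unit normal of modulus at most one.

\begin{lemma}\label{l:bar}
Let $O$ be a $\kappa$-barrier in a ball $B$, and let $G$ have finite perimeter in $B$, with $G\cap O\Subset B$. Then
$$P(G\setminus O;B)+\int_{G\cap O}\kappa\le P(G;B).$$
\end{lemma}
\begin{proof}
By \eqref{f:bar}, $|D(\varphi\1_{O^c})|(B)+\int_O\kappa\varphi\le\int|\nabla\varphi|$. If $G\Subset B$, take for $\varphi$ the mollifications of $\1_G$ and use lower semicontinuity. In general, apply this to $G\cap B'$, where $B'$ is a generic concentric ball with $G\cap O\Subset B'\Subset B$. The contributions of $\partial B'$ to the two sides cancel, and we let $B'$ increase to $B$.
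\end{proof}

Taking complements, we see that adding a $0$-barrier to a set does not increase its perimeter either, provided the change is compactly supported.

\subsection{Optimal partitions}
We normalize $\int u_i^2=1$ and set $\lambda_i:=\J(u_i)$. When dealing with one cell we drop the index. The following facts are proved in \cite{BFG}.
\begin{itemize}
\item[(F1)] $u\in SBV(\R^d)\cap H^1(\Om)$, $u=0$ a.e.\ outside $\Om$, and $0<\inf_\Om u\le\sup_\Om u<\infty$.
\item[(F2)] $\partial\Om=\overline{J_u}$, $\Ha^{d-1}(J_u)<\infty$, and $\Ha^{d-1}((\partial\Om\setminus J_u)\cap D)=0$.
\item[(F3)] For $x\in\partial\Om\cap D$, we have $\liminf_{\rho\to0}\rho^{1-d}\Ha^{d-1}(J_u\cap B_\rho(x))>0$.
\end{itemize}
Functions in $\X:=H^1(\Om)\cap L^\infty(\Om)$, extended by zero, belong to $SBV(\R^d)$ by \cite[Proposition 4.4]{AFP}. For $\psi\in\X$, and more generally for bounded $BV$ functions, we write
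$$\int\psi\,d\sigma:=\int_{\partial\Om}(\psi^++\psi^-)\,d\Ha^{d-1}.$$
Since the outer trace of $u$ on $\partial D$ vanishes, (F2) gives $\J(u)=\int_\Om|\nabla u|^2+\beta\int u^2d\sigma$. By optimality,
\begin{equation}\label{f:min}
\J(z)-\lambda\int z^2\ \ge\ 0\ =\ \J(u)-\lambda\int u^2
\end{equation}
for every bounded $0\le z\in SBV(\R^d)$ which vanishes outside $D$ and on the other cells.

A \emph{piece} of $\Om$ in a ball $B$ is a union $U$ of connected components of $\Om\cap B$. It induces a piece in every smaller ball. Its boundary measure, which counts inner cracks twice, is
$$\sigma_U:=(\1_U^++\1_U^-)\,\Ha^{d-1}\llcorner(\partial\Om\cap B)\ \ge\ |D\1_U|\llcorner B.$$
The \emph{regularity radius} $R(y)$ of $\Om$ is the supremum of the $\rho\geq0$ such that $\Om\cap B_\rho(y)$ is a finite disjoint union of standard sets in $B_\rho(y)$. The function $R$ is $1$-Lipschitz and vanishes only at points of $\partial\Om$.

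If $\partial D$ is of class $C^{1,1}$, we call every ball \emph{admissible}. Otherwise the admissible balls are those contained in $D$, and we set $\Lambda_D=0$. We fix a number
$$\Lambda\ge\max_i\frac{\lambda_i}\beta+2\beta+\Lambda_D,$$
and we set $V:=\beta^{-1/2}\log u$ in $\Om$. For a piece $U$ in $B_r(x)$ we define
$$a(U,x,r):=\max\Big\{r^{-\frac12}\osc_{U\cap B_r(x)}V,\ (\Lambda r)^{\frac14}\Big\},\qquad e(x,r):=r^{\frac12-d}\int_{\Om\cap B_r(x)}|\nabla V|.$$
The dilation $y\mapsto(y-x)/r$ maps an optimal partition to an optimal partition of the dilated box. It changes $\beta,\lambda,\Lambda,V$ into $r\beta,r^2\lambda,r\Lambda,r^{-1/2}V$ (the last up to an additive constant) and leaves $a,b,e$ invariant. We use it freely to normalize balls. In statements about sequences, the box, $k$ and $\beta$ may depend on $n$.

\section{Proof of Theorem \ref{t:main}}\label{sec:proof}

\subsection{A one-sided inequality}

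\begin{proposition}\label{p:one}
For every cell, the function $u$ is smooth in $\Om$ and
\begin{equation}\label{f:EL}
\int_\Om\nabla u\cdot\nabla\varphi+\beta\int u\varphi\,d\sigma=\lambda\int_\Om u\varphi\qquad\text{for all }\varphi\in\X.
\end{equation}
There is a vector field $X$ on $\Om$, with $|X|\le1$, such that for all $0\le\psi\in\X$
\begin{equation}\label{f:one}
\frac12\int_\Om|\nabla V|^2\psi+\int\psi\,d\sigma-\Lambda\int_\Om\psi\ \le\ \int_\Om X\cdot\nabla\psi\ \le\ \int_\Om|\nabla\psi|.
\end{equation}
Moreover,
\begin{equation}\label{f:glob}
\int_\Om|\nabla V|^2\le\beta|\Om|.
\end{equation}
\end{proposition}
\begin{proof}
Taking $z=u+t\varphi$ in \eqref{f:min} gives \eqref{f:EL}. Next let $0\le\psi\in\X$. For a.e.\ $t>0$ the function $z=u\1_{\{\psi\le t\}}$ is in $SBV(\R^d)$, and its traces on $\partial\Om$ are $u^\pm\1_{\{\psi^\pm\le t\}}$. Hence \eqref{f:min} yields
$$\int_{\{\psi>t\}}(|\nabla u|^2-\lambda u^2)+\beta\int u^2\1_{\{\psi>t\}}\,d\sigma\le\beta\int_{\Om\cap\partial^*\{\psi>t\}}u^2\,d\Ha^{d-1}.$$
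We integrate in $t$ by the coarea formula, and then replace $\psi$ by $\psi/u^2$. With $v=\log u$, we obtain
\begin{equation}\label{f:pre}
\int_\Om(|\nabla v|^2-\lambda)\psi+\beta\int\psi\,d\sigma\le\beta\int_\Om|\nabla\psi-2\psi\nabla v|.
\end{equation}
Let $\ell(\psi)$ be the left-hand side of \eqref{f:one}. Since $2\beta|\nabla v|\le\frac12|\nabla v|^2+2\beta^2$, inequality \eqref{f:pre} gives $\ell(\psi)\le\|\nabla\psi\|_{L^1}$. Therefore
$$F\mapsto\inf_{0\le\psi\in\X}\big\{\|F+\nabla\psi\|_{L^1}-\ell(\psi)\big\}$$
is a finite sublinear functional on $L^1(\Om;\R^d)$, bounded above by $\|F\|_{L^1}$. By the Hahn--Banach theorem it dominates a linear functional $F\mapsto\int X\cdot F$, with $|X|\le1$. The choice $F=-\nabla\psi$ gives \eqref{f:one}.

Finally, subtract \eqref{f:EL} with $\varphi=1/u$ from \eqref{f:pre} with $\psi=\1_\Om$. We get $\int_\Om|\nabla v|^2\le\beta\int_\Om|\nabla v|$, and \eqref{f:glob} follows from the Cauchy--Schwarz inequality.
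\end{proof}

Choosing $\psi=\varphi\1_U$ in \eqref{f:one}, we see that \emph{every piece is a $(-\Lambda)$-barrier}, and that
\begin{equation}\label{f:up}
\int_{\Om\cap B_r(x)}|\nabla V|^2+\sigma_\Om(B_r(x))\le Cr^{d-1}\qquad\text{if }\Lambda r\le1.
\end{equation}
Moreover $|D\psi|(\R^d)\le\int_\Om|\nabla\psi|+\int\psi\,d\sigma$, so the Sobolev inequality in $BV$ gives
\begin{equation}\label{f:sob}
c\|\psi\|_{L^{\frac d{d-1}}}+\frac12\int_\Om|\nabla V|^2\psi\le2\int_\Om|\nabla\psi|+\Lambda\int_\Om\psi\qquad\text{for all }0\le\psi\in\X.
\end{equation}

\begin{lemma}[\bf Density estimate]\label{l:dens}
Let $U$ be a piece in $B_r(x)$, with $x\in U$ and $\Lambda r\le1$. Then
$$|\{y\in U:\ |V(y)-V(x)|<\sqrt r\}|\ge cr^d.$$
\end{lemma}
\begin{proof}
Let $B_r(x)=B_1$. Set $h(y)=|y|+|V(y)-V(0)|$, $m(t)=|U\cap\{h<t\}|$ and $\zeta=(t-h)_+\1_U$, for $t\le1$. Then
$$2|\nabla\zeta^2|\le4\zeta(1+|\nabla V|)\le\tfrac12|\nabla V|^2\zeta^2+12\cdot\1_{\{\zeta>0\}}.$$
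By \eqref{f:sob} with $\psi=\zeta^2$, we have $c(t-s)^2m(s)^{\frac{d-1}d}\le13\,m(t)$ for $s<t$. Since $m(\frac12)>0$, (E1) applies.
\end{proof}

It follows that $|U\cap B_\rho(y)|\ge c\rho^d$ whenever $U$ is a piece in $B_\rho(y)$, $y\in\overline U$ and $\Lambda\rho\le1$. In particular, the components of $\Om\cap B$ are locally finite in any ball $B$, and so $\partial\Om_i\cap\partial\Om_j\subset\Gamma$ for $i\ne j$.

\subsection{Flat pieces}
Let $U$ be a nonempty piece in $B_1$, with $a:=a(U,0,1)\le1$. Then $\lambda\le\beta\Lambda\le\beta$ and $\sqrt\beta\le\sqrt\Lambda\le a^2$. Set
\begin{equation}\label{f:w}
m:=\inf_Uu,\qquad w:=\frac{u/m-1}{a\sqrt\beta}\quad\text{in }U,
\end{equation}
so that $0\le w\le2$ and $u\le3m$. We divide \eqref{f:EL} by $ma\sqrt\beta$ and estimate the boundary term by \eqref{f:one}. This gives
\begin{equation}\label{f:eqw}
\Big|\int_U\nabla w\cdot\nabla\varphi\Big|\le Ca\int_U(|\nabla\varphi|+|\varphi|)
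\end{equation}
for all $\varphi\in H^1(U)\cap L^\infty(U)$ vanishing near $\partial B_1$. Testing with $w\eta^2$, where $\eta$ is a cutoff function, we get
\begin{equation}\label{f:cac}
\int_{U\cap B_{3/4}}|\nabla w|^2\le C.
\end{equation}
Testing with $(w-t)_\pm\eta^2$ gives the usual Caccioppoli inequalities on level sets. Together with the Sobolev inequality \eqref{f:sob}, they are all that De Giorgi's proof of local boundedness requires. Hence, for $\theta\le\frac14$ and $t\in\R$,
\begin{equation}\label{f:DG}
\sup_{U\cap B_\theta}(w-t)_\pm\le C_\theta\big(\|(w-t)_\pm\|_{L^2(U\cap B_{2\theta})}+a\big).
\end{equation}

\begin{lemma}[\bf Almost minimality]\label{l:am}
Let $U$ be a piece in an admissible ball $B_r(x)$, with $a=a(U,x,r)\le1$. If $G\Delta U\Subset B_{r/2}(x)$, then
$$\sigma_U(B_{r/2}(x))\le P(G;B_{r/2}(x))+Ca^2r^{d-1}.$$
\end{lemma}
\begin{proof}
Let $B_r(x)=B_1$ and $U\neq\emptyset$. Let $O$ be the union of $\Om\setminus U$, of the other cells and of the exterior of $D$. It is a $(-\Lambda)$-barrier in $B_1$. By Lemma \ref{l:bar}, the set $G':=G\setminus O$ satisfies $P(G';B_{1/2})\le P(G;B_{1/2})+Ca^4$.

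Take a cutoff function $\eta\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$. Define $z=u$ outside $B_1$, and
$$z=\big(\eta m+(1-\eta)u\big)\1_{G'}+u\1_{\Om\setminus U}\qquad\text{in }B_1.$$
This function is a competitor in \eqref{f:min}. Passing from $u$ to $z$, the Dirichlet integral increases by at most $Cm^2a^2\beta$, by \eqref{f:w} and \eqref{f:cac}. The term $\lambda\int u^2$ decreases by at most $Cm^2\lambda\le Cm^2a^4\beta$. Outside $B_{1/2}$ the surface energy does not increase, because $z\le u$ there and the jumps of $z$ lie in $\partial\Om$. In $B_{1/2}$ the surface energy is subadditive on functions with disjoint supports, and $u\ge m$ on $U$. So it increases there by at most $\beta m^2\big(P(G';B_{1/2})-\sigma_U(B_{1/2})\big)$. The conclusion follows from \eqref{f:min}.
\end{proof}

\begin{lemma}\label{l:comp}
Let $U_n$ be pieces in the admissible ball $B_1$, with $a(U_n,0,1)\to0$. Up to a subsequence, $U_n$ converges in $L^1(B_{1/2})$ to a minimizer $E$ in $B_{1/2}$, and $\sigma_{U_n}\to|D\1_E|$ weakly$^*$ in $B_{1/2}$.
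\end{lemma}
\begin{proof}
By \eqref{f:up} we may assume that $U_n\to E$ in $L^1(B_{1/2})$, and that the traces on $\partial B_s$ converge for a.e.\ $s<\frac12$. For such an $s$ and $G\Delta E\Subset B_s$, apply Lemma \ref{l:am} to $(G\cap B_s)\cup(U_n\setminus B_s)$. Since $\sigma_{U_n}\ge|D\1_{U_n}|$, we get
$$P(E;B_s)\le\liminf_n\sigma_{U_n}(B_s)\le\limsup_n\sigma_{U_n}(B_s)\le P(G;B_s).$$
Thus $E$ is a minimizer, and the choice $G=E$ gives the convergence of the measures.
\end{proof}

\begin{lemma}[\bf Decay]\label{l:decay}
There are $\e_0,a_0,\theta\in(0,1)$, depending only on $d$, with the following property. If $U$ is a piece in an admissible ball $B_r(x)$, with $b(U,x,r)\le\e_0$ and $a(U,x,r)\le a_0$, then
$$b(U,x,\theta r)\le\e_0,\qquad a(U,x,\theta r)\le\theta^{1/4}a(U,x,r).$$
\end{lemma}
\begin{proof}
Let $\e_0=2^{-d}\e_*$. By (M2), a minimizer $E$ in $B_{1/2}$ with $b(E,0,\frac12)\le\e_*$ is standard in $B_{1/4}$. Its boundary is then a minimal graph, with universal interior estimates. Hence there is $C_0(d)$ such that, for $\theta\le\frac1{64}$,
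$$b(E,0,\theta)\le C_0\theta,\qquad\osc_{E\cap B_{2\theta}}w_\infty\le C_0\theta,$$
for every harmonic function $w_\infty\in H^1(E\cap B_{1/2};[0,2])$ with zero Neumann data on $\partial E\cap B_{1/2}$. Fix $\theta$ with $C_0\theta<\min\{\e_0,\theta^{3/4}\}$.

Suppose that no $a_0$ works. Then the conclusion fails for a sequence of pieces $U_n$ in $B_1$ with $b(U_n,0,1)\le\e_0$ and $a_n:=a(U_n,0,1)\to0$. Let $E$ be given by Lemma \ref{l:comp}. Then $b(E,0,\frac12)\le\e_*$, so $b(U_n,0,\theta)\le\e_0$ for large $n$.

Define $w_n$ by \eqref{f:w}. By \eqref{f:up}, \eqref{f:cac} and Ambrosio's theorem \cite[Theorems 4.7 and 4.8]{AFP}, a subsequence of $w_n\1_{U_n}$ converges in $L^2(B_{1/2})$ to an $SBV$ function $w_\infty$ vanishing outside $E$, and the approximate gradients converge weakly in $L^2$. Since $\sigma_{U_n}\to0$ on compact subsets of $E\cap B_{1/2}$, the limit has no jumps there. So $w_\infty\in H^1(E\cap B_{1/2})$, and by \eqref{f:eqw} it is harmonic with zero Neumann data.

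Thus on $E\cap B_{2\theta}$ the function $w_\infty$ takes its values in an interval of length $C_0\theta$. Applying \eqref{f:DG} with $t$ equal to the endpoints, we get $\osc_{U_n\cap B_\theta}w_n\le C_0\theta+o(1)$. The logarithm is $1$-Lipschitz on $[1,\infty)$, so $\osc_{U_n\cap B_\theta}V_n\le a_n\theta^{3/4}$ for large $n$. Also $(\Lambda_n\theta)^{1/4}\le\theta^{1/4}a_n$. Hence the conclusion holds for large $n$, a contradiction.
\end{proof}

\begin{proposition}[\bf Flat pieces are smooth]\label{p:flat}
There is $\e_1(d)>0$ with the following property. If $U$ is a piece in an admissible ball $B_r(x)$, with $a(U,x,r)\le\e_1$ and $b(U,x,r)\le\e_1$, then $U$ is standard in $B_{r/8}(x)$.
\end{proposition}
\begin{proof}
Let $B_r(x)=B_1$. If $\e_1$ is small, we can iterate Lemma \ref{l:decay} starting from any ball $B_{1/2}(z)$ with $z\in B_{1/2}$. This gives
\begin{equation}\label{f:hol}
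a(U,z,\rho)\le C\e_1\rho^{1/4}\qquad\text{for }z\in B_{1/2},\ \rho\le\tfrac12.
\end{equation}
By Lemma \ref{l:am}, $P(U;B_\rho(z))\le P(G;B_\rho(z))+C\e_1^2\rho^{d-\frac12}$ whenever $G\Delta U\Subset B_\rho(z)\subset B_{1/4}$. By (M2), $U\cap B_{1/8}$ is equivalent to a standard set $U^*\subset B_{1/8}$.

By \eqref{f:hol}, $u$ agrees a.e.\ on $U^*$ with a positive continuous function. Hence the open set $U^*$ does not meet $\overline{J_u}$, and $U^*\subset\Om$. As $U$ is relatively closed in $\Om\cap B_1$ and dense in $U^*$, we get $U^*\subset U$. Conversely, the open set $U\cap B_{1/8}$ lies in the closure of $U^*$, hence in $U^*$.
\end{proof}

\begin{corollary}\label{c:flat}
In the setting of Lemma \ref{l:comp}, every $y\in B_{1/2}\setminus\sing E$ is the centre of a ball in which $U_n$ is standard for all large $n$.
\end{corollary}
\begin{proof}
Choose $\rho$ with $b(E,y,\rho)<\e_1$, and note that $a(U_n,y,\rho)\to0$.
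\end{proof}

\subsection{Splitting}

\begin{lemma}\label{l:split}
Assume that $\Lambda r\le1$ and $e(x,r)\le\e$, where $0<\e\le c$. Then $V(\Om\cap B_{r/2}(x))$ is covered by $N$ intervals of length $C\e^{\frac1{2d+1}}\sqrt r$. In particular, the oscillation of $V$ on each component of $\Om\cap B_{r/2}(x)$ is at most $C\e^{\frac1{2d+1}}\sqrt r$.
\end{lemma}
\begin{proof}
Let $B_r(x)=B_1$ and $\delta=C_1\e^{\frac1{2d+1}}\le1$, with $C_1(d)$ to be chosen. Given $y\in\Om\cap B_{1/2}$, set
$$h(z)=2|z-y|+\delta^{-1}|V(z)-V(y)|,\qquad m(t)=|\Om\cap\{h<t\}|.$$
Lemma \ref{l:dens} in the ball of centre $y$ and radius $\delta^2/16$ gives $m(\frac12)\ge c\delta^{2d}$. This is at least $\e/\delta$ if $C_1$ is large. By \eqref{f:sob} with $\psi=(t-h)_+$, for $\frac12\le s<t\le1$ we have
$$c(t-s)m(s)^{\frac{d-1}d}\le5m(t)+2\e/\delta\le7m(t).$$
By (E1), the set $\{z\in\Om\cap B_1:|V(z)-V(y)|<\delta\}$ has measure at least $c$. So a $2\delta$-separated subset of $V(\Om\cap B_{1/2})$ has at most $N$ elements.
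\end{proof}

\begin{proposition}\label{p:small}
Let $\Om_n$ be cells such that $B_\rho(x)$ is admissible, $\Lambda_n\to0$ and $e_n(x,\rho)\to0$. Up to a subsequence, the components $U_n^1,\dots,U_n^l$ of $\Om_n\cap B_{\rho/2}(x)$ which meet $B_{\rho/4}(x)$ converge in $L^1(B_{\rho/4}(x))$ to minimizers $E^1,\dots,E^l$. Moreover,
$$\liminf_nR_n(y)>0\qquad\text{for all }y\in B_{\rho/4}(x)\setminus\bigcup_j\sing E^j.$$
\end{proposition}
\begin{proof}
The number of these components is bounded by Lemma \ref{l:dens}, and $a(U_n^j,x,\rho/2)\to0$ by Lemma \ref{l:split}. Apply Lemma \ref{l:comp} and Corollary \ref{c:flat} to each of them.
\end{proof}

\begin{corollary}\label{c:eps}
Let $B_r(x)$ be admissible.
\begin{itemize}
\item[(a)] For every $\eta>0$ there is $\e=\e(d,\eta)>0$ such that $\Lambda r\le\e$ and $e(x,r)\le\e$ imply
$$\Ha^{d-1}_\infty\big(\{R<\e r\}\cap B_{r/8}(x)\big)\le\eta r^{d-1}.$$
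\item[(b)] If $d\le7$, there is $\e_2(d)\in(0,1)$ such that $\Lambda r\le\e_2$ and $e(x,r)\le\e_2$ imply $R(x)>0$. Moreover, every piece $U$ with $a(U,x,r)\le\e_2$ is standard in some ball centred at $x$.
\end{itemize}
\end{corollary}
\begin{proof}
Argue by contradiction with $B_r(x)=B_1$ and $\e=1/n$. The functions $R_n$ are $1$-Lipschitz. So by Proposition \ref{p:small}, the sets $\{R_n<1/n\}\cap B_{1/8}$ accumulate only on $\bigcup_j\sing E^j\cap\overline{B_{1/8}}$. This compact set is $\Ha^{d-1}$-negligible, and empty if $d\le7$. The last assertion follows in the same way from Corollary \ref{c:flat}.
\end{proof}

\subsection{Blow-up at contact points}
A \emph{blow-up sequence} is a sequence of cells $\Om_n$ such that $\Lambda_n\to0$ and every fixed ball is admissible for large $n$. By \eqref{f:up}, after passing to a subsequence we may assume the following.
\begin{itemize}
\item The functions $\min\{R_n,1\}$ converge locally uniformly. We call $Z$ the zero set of the limit.
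\item The functions $\min\{{\rm dist}(\cdot,\R^d\setminus\Om_n),1\}$ converge locally uniformly. We call $\Om_\infty$ the open set where the limit is positive.
\item $\1_{\Om_n}\nabla V_n\rightharpoonup\xi$ and $\1_{\Om_n}|\nabla V_n|\rightharpoonup g$ in $L^2_{\rm loc}$, and $\1_{\Om_n}X_n\to X$ weakly$^*$ in $L^\infty$.
\end{itemize}

\begin{proposition}[\bf Structure of blow-up limits]\label{p:str}\
\begin{itemize}
\item[(a)] The closed set $Z$ is $\Ha^{d-1}$-negligible.
\item[(b)] In a small ball centred at any $y\notin Z$, the set $\Om_\infty$ is the disjoint union of at most two connected $C^1$ epigraphs, each having $y$ in its closure. Moreover $\Om_n\to\Om_\infty$ in $L^1_{\rm loc}$.
\item[(c)] The field $\xi$ is divergence free and curl free in $\Om_\infty$, it vanishes a.e.\ outside $\Om_\infty$, and $g=|\xi|$.
\item[(d)] If $B$ is a ball or $\R^d$, every component $W$ of $\Om_\infty\cap B$ is a $\frac12|\xi|^2$-barrier in $B$. These components are locally finite in $B$.
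\end{itemize}
\end{proposition}
\begin{proof}
(a) Since $g\in L^2_{\rm loc}$, for $\Ha^{d-1}$-a.e.\ $y$ we have
$$\lim_ne_n(y,\rho)\le C\Big(\rho^{1-d}\int_{B_\rho(y)}g^2\Big)^{1/2}\to0\qquad\text{as }\rho\to0.$$
For fixed $\e,\rho$ and large $n$, the set $Z\cap B_\rho(y)$ is contained in $\{R_n<\e\rho\}$. So Corollary \ref{c:eps}(a) gives $\Ha^{d-1}_\infty(Z\cap B_{\rho/8}(y))=o(\rho^{d-1})$ at such points. Now use (E2).

(b) There is $\rho>0$ such that, for large $n$, $\Om_n\cap B_{2\rho}(y)$ is a disjoint union of standard sets $U_n^j$. These are pieces, and at most $N$ of them meet $B_\rho(y)$. Along a further subsequence they converge in the $C^1$ sense to disjoint standard sets $U^j$, whose union is $\Om_\infty$ in $B_\rho(y)$. At most two of the $U^j$ have $y$ in their closure, and these are connected in a small ball centred at $y$. As $|Z|=0$, the $L^1_{\rm loc}$ convergence follows.

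(c) In $\Om_n$ we have $-\Delta V_n=\sqrt{\beta_n}\,|\nabla V_n|^2+\lambda_n/\sqrt{\beta_n}$. The right-hand side tends to $0$ in $L^1_{\rm loc}(\Om_\infty)$, because $\beta_n\le\Lambda_n$ and $\lambda_n\le\beta_n\Lambda_n$. By interior elliptic estimates, $\nabla V_n\to\xi$ in $L^1_{\rm loc}(\Om_\infty)$. Together with (b) and the $L^2$ bound, this gives the claim.

(d) Let $y\in B\setminus Z$, and let $\varphi\ge0$ be smooth and supported in a small ball as in (b). Use $\psi=\varphi\1_{U_n^j}$ in \eqref{f:one}, pass to the limit, and sum over the sets $U^j$ which lie in $W$ near $y$. We obtain
$$\int\varphi\,d|D\1_W|+\frac12\int_W|\xi|^2\varphi\le\int_WX\cdot\nabla\varphi.$$
This inequality is linear in $\varphi$. By a partition of unity it holds for all $0\le\varphi\in C^\infty_c(B\setminus Z)$, and so does \eqref{f:bar}. Now let $0\le\varphi\in C_c^\infty(B)$. By (a) there are cutoff functions $\chi_j$, equal to $1$ near $Z\cap\spt\varphi$, with supports shrinking to this set and $\int|\nabla\chi_j|\to0$. Testing with $\varphi(1-\chi_j)$, we see that $W$ has locally finite perimeter in $B$ and satisfies \eqref{f:bar}.

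In particular $c\|\varphi\1_W\|_{L^{d/(d-1)}}\le2\int_W|\nabla\varphi|$. By (E1), $|W\cap B_\rho(y)|\ge c\rho^d$ whenever $y\in W$ and $B_\rho(y)\subset B$. This gives local finiteness.
\end{proof}

The next lemma is the key to Theorem \ref{t:main}.

\begin{lemma}[\bf Touching components carry no energy]\label{l:touch}
Let $W$ be a component of $\Om_\infty\cap B$, and let $O$ be a $0$-barrier in $B$ with $|O\cap W|=0$. If $\overline W\cap\spt O\cap B\ne\emptyset$, then $\xi=0$ in $W$.
\end{lemma}
\begin{proof}
To fix notation, assume that $0\in\overline W\cap\spt O$ and $B_2\Subset B$.

\smallskip
\emph{Step 1: a minimizer in between.} For $\rho\le1$, let $M_\rho$ minimize $P(\cdot\,;B_2)$ among the sets which agree with $W$ outside $B_\rho$. By Lemma \ref{l:bar} we may add $W$ to $M_\rho$, and then remove $O$ from it, without increasing the perimeter. Set $M=M_1$. By submodularity of the perimeter we may also replace $M_\rho$ by $M_\rho\cap M$. Thus, up to negligible sets,
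$$W\subset M_\rho\subset M\subset\R^d\setminus O,$$
and so $0\in\partial M_\rho\cap\partial M$.

\smallskip
\emph{Step 2: the set $T:=\overline W\cap\partial M\cap B_1$ has positive $\Ha^{d-1}$ measure.} For $\rho<1$, let $S_\rho$ be the component of $\partial M\cap B_\rho$ through $0$. By (M3), $S_\rho\subset\partial M_\rho$. We claim that
\begin{equation}\label{f:T}
\overline{S_\rho}\cap\partial B_\rho\subset T.
\end{equation}
Let $p\in\overline{S_\rho}\cap\partial B_\rho$, so that $p\in\spt M_\rho$. If $p\notin\overline W$, then $M_\rho$ is contained in $B_\rho$ near $p$. Cut off a small cap of $B_\rho$ at $p$ by a hyperplane. This removes a set of positive measure from $M_\rho$, does not change $M_\rho$ outside $B_\rho$, and strictly decreases its perimeter. This contradiction proves \eqref{f:T}.

Suppose that $\Ha^{d-1}(T)=0$. By Eilenberg's inequality and \eqref{f:T}, there is $\rho<1$ with $\Ha^{d-2}(\overline{S_\rho}\cap\partial B_\rho)=0$. The set $S_\rho$ is relatively open and closed in $\partial M\cap B_\rho$. So it has positive area, and it is stationary under deformations supported away from $\overline{S_\rho}\cap\partial B_\rho$. By the area bound in (M1), there are cutoff functions $\chi_j$, equal to $1$ near this compact set and with supports shrinking to it, such that $\int_{S_\rho}|\nabla\chi_j|\,d\Ha^{d-1}\to0$. Testing stationarity with the field $(1-\chi_j(x))x$ gives $(d-1)\Ha^{d-1}(S_\rho)=0$, a contradiction.

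\smallskip
\emph{Step 3: adherence.} By Step 2 we can pick $p\in T\setminus(Z\cup\sing M)$. Since $W\subset M$, Proposition \ref{p:str}(b) shows that near $p$, in suitable coordinates,
$$W=\{x_d>f\},\qquad M=\{x_d>f_0\},\qquad f\ge f_0,\qquad f(p')=f_0(p').$$
Here $f$ is $C^1$ and $f_0$ is a smooth solution of the minimal surface equation. For $0\le\eta\in C_c^\infty$ supported near $p'$, let $W_t$ be obtained from $W$ by replacing $f$ with $f+t\eta$. Lemma \ref{l:bar}, applied to the complement of $W_t$, gives
\begin{equation}\label{f:Wt}
\frac12\int_{W\setminus W_t}|\xi|^2\le P(W_t;B_1)-P(W;B_1)\qquad\text{for small }t>0.
\end{equation}
In particular $f$ is a weak supersolution of the minimal surface equation. So $f-f_0$ is a nonnegative supersolution of a linear, uniformly elliptic equation in divergence form. By the strong maximum principle, $f=f_0$ near $p'$.

\smallskip
\emph{Step 4: unique continuation.} The right-hand side of \eqref{f:Wt} is now $O(t^2)$. Choosing $\eta=1$ near $p'$, we find that $\int_{\{0<x_d-f_0<t\}}|\xi|^2=O(t^2)$ near $p$. Hence the functions $\zeta_t=\min\{(x_d-f_0)_+/t,1\}$ satisfy $\int|\xi||\nabla\zeta_t|=O(t^{1/2})$ near $p$. Multiplying test functions by $\zeta_t$ and letting $t\to0$, we see that $\1_W\xi$ is divergence free and curl free in a whole ball centred at $p$. It is therefore analytic in this ball. It vanishes on one side of $\partial M$, so it vanishes in the ball. As $\xi$ is analytic in the connected set $W$, we conclude that $\xi=0$ in $W$.
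\end{proof}

We now fix an optimal partition and a point $x$, with $x\in D$ or $\partial D$ of class $C^{1,1}$. Let $U,U'$ be disjoint sets, each of which is either a piece of some cell in a ball containing $x$ or the exterior of $D$. Given $r_n\to0$, we dilate by $y\mapsto(y-x)/r_n$. Up to a subsequence, each cell gives a blow-up sequence as above, and $U,U'$ converge in $L^1_{\rm loc}$ to disjoint $0$-barriers $E,E'$. Set
$$K:=\spt E\cap\spt E'.$$
By Lemma \ref{l:dens}, $K$ contains all the limit points of the dilations of $\overline U\cap\overline{U'}$.

\begin{proposition}\label{p:contact}
For every cell and every $y\in K$, there is $\rho>0$ such that $e_n(y,\rho)\to0$. Consequently $Z\cap K$ is empty if $d\le7$, and has dimension at most $d-8$ otherwise.
\end{proposition}
\begin{proof}
Let $W$ be a component of $\Om_\infty$. A connected open set compactly contained in $W$ lies in $\Om_n$ for large $n$, so it is either contained in the dilation of $U$ or disjoint from it. Hence $\1_E$ is constant on $W$, and so is $\1_{E'}$. Therefore $W$ is disjoint from at least one of the barriers $E,E'$. By Lemma \ref{l:touch}, $\xi=0$ on every component whose closure contains $y$.

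The components are locally finite, so $g=|\xi|=0$ in some ball $B_\rho(y)$. This means that $e_n(y,\rho)\to0$. By Proposition \ref{p:small}, $Z\cap B_{\rho/4}(y)$ is contained in the singular sets of finitely many minimizers, and (M1) applies.
\end{proof}

\subsection{Optimal regularity and conclusion}

\begin{proposition}\label{p:C11}
Let $x\in\bigcup_i\partial\Om_i$, with $x\in D$ or $\partial D$ of class $C^{1,1}$. If the regularity radii of all the cells are positive at $x$, then $x$ is regular.
\end{proposition}
\begin{proof}
Two disjoint $C^1$ domains with a common boundary point are tangent there and leave no room for a third one. So near $x$ the union of the cells consists of $U_1=\{x_d>f_1\}$ and possibly $U_2=\{x_d<f_2\}$, with $f_1\ge f_2$ of class $C^{1,1/8}$. If $x\in\partial D$, only $U_1$ is present, and we describe the exterior of $D$ as $\{x_d<f_2\}$ with $f_2\in C^{1,1}$. We call this the boundary case.

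Let $u$ and $\lambda$ denote the eigenfunction and the eigenvalue of the cell containing $U_j$. By \eqref{f:EL} and \cite{Li}, $u$ is $C^{1,\alpha}$ up to the graph of $f_j$, for some $\alpha\in(0,\frac18]$. We extend it across the graph as a positive $C^1$ function. Set
$$\M f:=\dv\frac{\nabla f}{\sqrt{1+|\nabla f|^2}}=A(\nabla f):D^2f,\qquad h_j:=(\lambda+2\beta^2)u^2-|\nabla u|^2,\qquad\omega_j:=\beta u^2,$$
where $h_j$ and $\omega_j$ are evaluated on the graph of $f_j$. Thus $h_j\in C^{0,\alpha}$ and $0<\omega_j\in C^1$.

Replace $f_1$ by $f_1+t\eta$. A direct computation using the Robin condition shows that the derivative of the energy at $t=0$ is $\langle h_1-\omega_1\M f_1,\eta\rangle$. For $f_2$ it is $-\langle h_2+\omega_2\M f_2,\eta\rangle$. If there is no $f_2$, optimality gives $\omega_1\M f_1=h_1$, and Schauder's estimates conclude the proof. Otherwise set $q:=f_1-f_2\ge0$. Optimality gives
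\begin{equation}\label{f:free}
\omega_1\M f_1=h_1,\quad\omega_2\M f_2=-h_2\qquad\text{in }\{q>0\},
\end{equation}
and, moving both graphs together,
\begin{equation}\label{f:bal}
\omega_1\M f_1+\omega_2\M f_2=h_1-h_2\qquad\text{everywhere}.
\end{equation}
In the boundary case only the first equation in \eqref{f:free} is available, but $\M f_2$ is bounded.

\smallskip
\emph{Bounded mean curvature.} In the rest of the proof the constants depend on the partition. By the barrier property, $\M f_1\le\Lambda$ and $\M f_2\ge-\Lambda$ in the sense of distributions. Write $\M f_1-\M f_2=\dv(\tilde A\nabla q)$, with $\tilde A$ continuous and elliptic. By \eqref{f:free} this distribution is at least $-C$ in $\{q>0\}$. Testing with $\eta\min\{q/\e,1\}$, $\eta\ge0$, and letting $\e\to0$, we see that the same bound holds everywhere. Hence $\M f_1$ and $\M f_2$ are bounded, and $f_j\in W^{2,s}_{\rm loc}$ for all $s<\infty$.

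\smallskip
\emph{Bounded second derivatives.} Let $q(x_0)=0$. The two graphs have the same tangent plane at $x_0$, given by an affine function $\ell_0$. Freeze the coefficients, setting $\mathcal L=A(\nabla\ell_0):D^2$. Then
$$|\mathcal Lf_j-\M f_j|\le C|x'-x_0|^\alpha|D^2f_j|.$$
For $s$ large, the $L^s$ average of the right-hand side on $B_\rho(x_0)$ is at most $C\rho^{\alpha/2}$. So the $L^s$ averages of $\mathcal Lq$ are bounded, and Harnack's inequality gives $q\le C|x'-x_0|^2$.

In the boundary case this already yields
\begin{equation}\label{f:quad}
|f_j-\ell_0|\le C|x'-x_0|^2,\qquad j=1,2.
\end{equation}
In the other case, set $F=\omega_1(x_0)(f_1-\ell_0)+\omega_2(x_0)(f_2-\ell_0)$. By \eqref{f:bal}, $\mathcal LF$ is a constant plus a term whose $L^s$ average on $B_\rho(x_0)$ is at most $C\rho^{\alpha/2}$. The pointwise Schauder estimate \cite[Theorem 8.1]{CC} gives $|F|\le C|x'-x_0|^2$. With the bound on $q$, we obtain \eqref{f:quad} again.

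The constant in \eqref{f:quad} is locally uniform in $x_0$. So $D^2f_j$ is locally bounded a.e.\ on $\{q=0\}$. At a point at distance $\rho$ from $\{q=0\}$, we apply Schauder's estimate to \eqref{f:free} in a ball of radius $\rho/2$, after subtracting the function $\ell_0$ of a nearest point $x_0$. By \eqref{f:quad}, $|D^2f_j|\le C$ there too.
\end{proof}

\noindent{\bf Conclusion of the proof of Theorem \ref{t:main}.} By Proposition \ref{p:C11}, it is enough to study the zero set of the regularity radius $R$ of each cell.

\smallskip
(i) The set $\Gamma\cap D$ is covered by countably many sets $\overline U\cap\overline{U'}\cap B$, where $B\subset D$ is a ball and $U,U'$ are distinct components of $B\cap\bigcup_i\Om_i$. Fix one of these sets and one cell, and let $A=\{R=0\}\cap\overline U\cap\overline{U'}\cap B$. If we blow up at $x\in A$, all the limit points of the dilations of $A$ lie in $Z\cap K$. For $d\le7$ this set is empty by Proposition \ref{p:contact}, so $A=\emptyset$.

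Let $d\ge8$ and $s>d-8$, and suppose that $\Ha^s(A)>0$. By (E2) we can choose $x$ and $r_n$ so that the dilations of $A$ have $\Ha^s_\infty$ content at least $c>0$ in $B_1$. But the compact set $Z\cap K\cap\overline{B_1}$ is $\Ha^s$-negligible, and any open cover of it contains these dilations for large $n$. This is a contradiction.

\smallskip
(ii) Suppose that $x\in D$ lies in the closure of three cells. Blow up at $x$, taking two of them as $U,U'$, so that $0\in K$. By Propositions \ref{p:contact} and \ref{p:small} and Lemma \ref{l:dens}, the three cells give three pairwise disjoint minimizers in a ball centred at $0$, each having $0$ in its support. Each one is contained in the complement of the others. By (M3), their boundaries have the same component through $0$. At a smooth point of this component each of the three sets has density $\frac12$, which is impossible.

\smallskip
(iii) Let $x\in\partial D\cap\partial\Om_i$. Take $U=\Om_i$ and let $U'$ be the exterior of $D$, so that $E'$ is a half-space and $0\in K$. The argument of (ii), with $E'$ as one of the three minimizers, shows that $x$ is not in the closure of another cell. The minimizers $E^j$ given by Propositions \ref{p:contact} and \ref{p:small} are disjoint from $E'$. By (M3), each one is either empty or a half-space near $0$. Hence $0\notin\sing E^j$ for all $j$, and $R(x)>0$.

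\smallskip
(iv) We claim that there is $\e(d)\in(0,1)$ with the following property. If $\Lambda r\le\e$ and $B_{r/\e}(x)$ is admissible, then $\{R=0\}\cap B_r(x)$ is covered by finitely many balls with radii $r_j\ge\e r$ and $\sum_jr_j^{d-1}\le\frac12r^{d-1}$. If not, we find a blow-up sequence of counterexamples with $B_r(x)=B_1$ and $\e=1/n$. By Proposition \ref{p:str}(a), $Z\cap\overline{B_1}$ is covered by finitely many open balls with $\sum_jr_j^{d-1}\le\frac12$. For large $n$ these balls cover $\{R_n=0\}\cap B_1$, a contradiction.

Choose $c\in(0,1)$ with $\e^{-c}\le\frac32$. Then $\sum_jr_j^{d-1-c}\le\frac34r^{d-1-c}$. Iterating the claim, we find that every compact subset of $\{R=0\}\cap D$ is $\Ha^{d-1-c}$-negligible.

Finally let $d\le7$ and $x\in\Sigma\cap D$. By (i), only one cell $\Om$ meets a small neighbourhood of $x$, and $R(x)=0$. Suppose that the empty chamber has zero lower density at $x$. Then there is a blow-up at $x$ for which $\Om_\infty$ has full measure. Let $\nu$ be a weak$^*$ limit of the measures $\sigma_{\Om_n}$. We have $\nu\ne0$ by (F3), $\nu(Z)=0$ by \eqref{f:up}, and $\nu(\Om_\infty)=0$. So $\Om_\infty$ does not contain $\R^d\setminus Z$. The latter set is connected, because $\Ha^{d-1}(Z)=0$. Hence every component $W$ of $\Om_\infty$ has a boundary point $p\notin Z$.

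Since $\Om_\infty$ has full measure, in a small ball centred at $p$ it has exactly two components, which touch at $p$. By Proposition \ref{p:str}(d) and Lemma \ref{l:touch}, $\xi$ vanishes on both, hence on $W$ by analyticity. So $\xi\equiv0$ and $e(x,r_n)\to0$. Corollary \ref{c:eps}(b) gives $R(x)>0$, a contradiction. \qed

\section{Proof of Theorem \ref{t:small}}\label{sec:small}

In this section the constants depend on $D$.

\begin{lemma}\label{l:lam}
Every optimal partition satisfies $\max_i\lambda_i\le C\beta k^{1/d}$.
\end{lemma}
\begin{proof}
Let $r=c_0k^{-1/d}$. If $c_0=c_0(D)$ is small, then $D$ contains $k$ disjoint balls of radius $r$, and $D':=\{x:B_r(x)\subset D\}$ has measure at least $|D|/2$. Comparison with the characteristic functions of these balls gives $\sum_j\lambda_j\le dk\beta/r$. Set
$$m_j(x)=\int_{B_r(x)}u_j^2,\qquad s_j(x)=\int_{\partial B_r(x)}u_j^2\,d\Ha^{d-1}.$$
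Then $\int m_j\,dx=|B_r|$ and $\int s_j\,dx=d|B_r|/r$. By Chebyshev's inequality, if $c_0$ is small there is $x\in D'$ such that $\Ha^{d-1}(\partial B_r(x)\cap\partial\Om_j)=0$ for all $j$, and
$$\sum_jm_j(x)\le\frac12,\qquad\sum_j\big(\lambda_jm_j(x)+\beta s_j(x)\big)\le\frac{C\beta}r.$$
Given $i$, replace $u_i$ by $\1_{B_r(x)}$, and replace $u_j$ by $u_j\1_{\R^d\setminus B_r(x)}$ for $j\ne i$. The new $i$-th quotient is $d\beta/r$. For $j\ne i$, the new quotient is at most
$$\frac{\lambda_j+\beta s_j}{1-m_j}\le\lambda_j+2(\lambda_jm_j+\beta s_j).$$
By optimality, $\lambda_i\le C\beta/r$.
\end{proof}

We may therefore take $\Lambda=C(\beta+k^{1/d})$. Set $r=\e_2^4/\Lambda$, with $\e_2$ as in Corollary \ref{c:eps}(b). By \eqref{f:glob} and the Cauchy--Schwarz inequality, the cell $\Om_i$ satisfies
\begin{equation}\label{f:fin}
e(x,r)\le C\big(\beta|\Om_i|\Lambda^{d-1}\big)^{1/2}\qquad\text{for every }x.
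\end{equation}

\smallskip
(i) Let $x\in\Sigma\cap\partial\Om_i$. By Theorem \ref{t:main}(i) and (iii), $x$ is not in the closure of any other cell. So by Proposition \ref{p:C11} the regularity radius of $\Om_i$ vanishes at $x$. By Corollary \ref{c:eps}(b) and \eqref{f:fin}, $\beta|\Om_i|\Lambda^{d-1}\ge c$. Since $\sum_i|\Om_i|\le|D|$, at most $C\beta\Lambda^{d-1}$ cells can satisfy this inequality.

\smallskip
(ii) Assume that $\delta\le1$. Then $\Lambda\le Ck^{1/d}$, and $\beta|\Om_i|\Lambda^{d-1}\le C\delta L$. For small $\delta$, the proof of (i) shows that all the points of $\partial\Om_i$ are regular. It remains to exclude that a component $U$ of $\Om_i$ lies on both sides of its boundary.

By Lemma \ref{l:dens}, $\Om_i$ is covered by at most $C|\Om_i|r^{-d}\le CL$ balls of radius $r/2$. By Lemma \ref{l:split} and \eqref{f:fin}, the connected set $V(U)$ is then covered by $CL$ intervals of length $C(\delta L)^{\frac1{4d+2}}\sqrt r$. Hence
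$$\osc_UV\le CL(\delta L)^{\frac1{4d+2}}\sqrt r\le\e_2\sqrt r$$
if $\delta=\delta(D,L)$ is small. Thus $a(U,x,r)\le\e_2$ for every $x\in\partial U$. By Corollary \ref{c:eps}(b), $U$ is a single epigraph near $x$. As $x$ is regular, this epigraph is of class $C^{1,1}$. \qed

\end{document}
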